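# Close local fields: the sharp form of Deligne's theorem and its converse

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a local field with finite residue field of characteristic $p$, ring of integers $\mathfrak o$, maximal ideal $\mathfrak p$ and absolute ramification index $e\le+\infty$. We classify the quotients $G_F/G_F^r$ of absolute Galois groups by ramification subgroups. As an abstract profinite group, $G_F/G_F^r$ determines, and is determined by, the number $r$ and the ring $\mathfrak o/\mathfrak p^n$, where $n=\lceil r-\min(r/p,\,e/(p-1))\rceil$. One implication extends Deligne's theorem on close local fields to its exact range. The other is a version at finite level, with no hypothesis on filtrations, of the theorem of Mochizuki and Abrashkin. As an application, we show that $F$ is determined by the contributions of the various Galois groups to Serre's mass formula.

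*Keywords:* close local fields, ramification filtration, local Grothendieck conjecture, Serre's mass formula.

## 1. Introduction

Let $F$ be a local field with finite residue field $k$ of characteristic $p$ and cardinality $q$. Denote its normalised valuation by $v$, its ring of integers by $\mathfrak o$ and its maximal ideal by $\mathfrak p$. Put $e=v(p)$ and $e_1=e/(p-1)$; both are $+\infty$ in characteristic $p$. For real $r>0$, put $\mathfrak p^r=\mathfrak p^{\lceil r\rceil}$ and
$$\Pi_r(F)=G_F/G_F^r,$$
where $G_F$ is the absolute Galois group, filtered in the upper numbering. This group governs the extensions of $F$ all of whose ramification breaks are $<r$.

Serre's mass formula [14] says that $\sum_E q^{-c(E)}=n$, where $E$ runs through the totally ramified separable extensions of degree $n$ in a fixed separable closure, and $c(E)+n-1$ is the valuation of the discriminant. The total is the same for every $F$. Dalawat [4] computed the contribution of each Galois closure group in degree $p$, and Monnet [11] did so in degree $4$. The computation in [4] rests on a filtered galoisian module which, below the level corresponding to $pe_1$, has the same shape in both characteristics. One is led to ask how much of $F$ is seen by its extensions of bounded ramification, and how much by its refined mass formulae. We answer both questions.

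Two classical results bear on the first. Deligne [5] proved that an isomorphism $\mathfrak o/\mathfrak p^n\simeq\mathfrak o'/\mathfrak p'^n$ gives rise to an isomorphism $\Pi_n(F)\simeq\Pi_n(F')$. In the other direction, although $G_F$ does not determine $F$ [9], it does so when endowed with its entire ramification filtration. This is due to Mochizuki [10] in characteristic $0$ and to Abrashkin [1], [2] in general. Put
$$\lambda(F,r)=r-\min\Big(\frac rp,\ \frac e{p-1}\Big).$$
Our main result (th. 16) is that, for abstract profinite groups,
$$\Pi_r(F)\simeq\Pi_{r'}(F')\iff r=r'\ \text{ and }\ \mathfrak o/\mathfrak p^{\lambda(F,r)}\simeq\mathfrak o'/\mathfrak p'^{\lambda(F',r)}.$$

Thus the literal converse of Deligne's theorem is false, because the theorem is not optimal. For $n\ge e$, the ring $\mathfrak o/\mathfrak p^n$ determines $\Pi_{n+e_1}(F)$, and this larger group gives the ring back. We also compare the isomorphisms on the two sides (th. 17). It follows that a $p$-adic field is determined by the list of finite groups which occur over it with breaks $<r$, for a single explicit $r$ (cor. 20). As for the second question, the refined mass formulae in all degrees determine $F$ (th. 24).

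Here is how the proof goes. The abelianisations of the open subgroups of $\Pi_r(F)$ reveal all differents, hence the filtration. An isomorphism of groups then gives, by class field theory, an isomorphism $\theta$ of truncated multiplicative groups, and we have to show that $\theta$ is additive.

Abrashkin's theorem and a compactness argument give additivity at a level which tends to infinity with $r$, at an unknown rate. We make this weak statement sharp by applying it at the top of a tower whose breaks lie just below $r$, and coming down by the norm, which is additive to a known precision. This settles the case $r\le pe_1$. For larger $r$ we argue by induction, extracting a $p$-th root of a uniformiser. Conversely, to construct isomorphisms, we apply Deligne's theorem equivariantly to such a kummerian extension.

The construction for $r\le pe_1$ (prop. 13) is essentially known from the theory of fields of norms [16]. Apart from standard facts about local fields and profinite groups, we use only Deligne's theorem and Abrashkin's theorem for $k((t))$.

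## 2. Contents

In §3 we recall what is needed about ramification and state the two theorems just mentioned. The filtration is recovered in §4. The addition is recovered in §5 for $r\le pe_1$ and in §6 in general. Isomorphisms are constructed in §7. The classification and its first consequences are in §8, and the application to mass formulae is in §9.

## 3. Ramification and truncations

Objects attached to another local field carry a subscript or a prime. Put $U^x=1+\mathfrak p^x$ for real $x>0$; the *level* of a principal unit $u$ is $v(u-1)$. Let $F^{<r}$ be the fixed field of $G_F^r$. We write $\Phi_p$ for the $p$-th cyclotomic polynomial.

We recall some facts from [13, ch. IV, V, XV] and [16, §1]. A finite separable extension $L|F$ has a Herbrand function $\psi_{L|F}$. It is convex and piecewise linear, vanishes at $0$, has slopes between $1$ and the ramification index $e(L|F)$, and is transitive in towers. We abbreviate $\psi_{L|F}(x)$ to $x_L$. Then
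$$G_F^x\cap G_L=G_L^{x_L}.\tag{1}$$
If $L|F$ is tame, then $x_L=e(L|F)x$. If $L\subset F^{<r}$, then $\psi_{L|F}$ has slope $e(L|F)$ on $[r,+\infty[$, and $\mathrm{Gal}(F^{<r}|L)=\Pi_{r_L}(L)$.

Suppose that $L|F$ is galoisian, with inertia group $H_0$. Let $y$ be a uniformiser of $L$, and put $i(\sigma)=v_L(\sigma y/y-1)$ for $\sigma\in H_0$. Then
$$|H_0|\,\psi_{L|F}^{-1}(x)=\sum_{\sigma\in H_0}\min(i(\sigma),x)\qquad(x\ge0),\tag{2}$$
and $L\subset F^{<r}$ if and only if $i(\sigma)<r_L$ for every $\sigma\ne1$ in $H_0$.

If $L|F$ is ramified and cyclic of degree $p$, with break $c$, then $x_L=\max(x,\,px-(p-1)c)$. Extending $v$ to $L$, we have [13, V, §3]
$$v(\mathrm{Tr}_{L|F}\,z)\ge v(z)+(1-1/p)c.\tag{3}$$
Such an $L$ exists for every integer $c$ prime to $p$ with $0<c<pe_1$ [6, III, §2]. If $F$ contains a primitive $p$-th root of $1$ and $v(a)$ is prime to $p$, then $F(\sqrt[p]a)$ has break $pe_1$.

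The reciprocity map identifies $\Pi_r(F)^{\rm ab}$ with the profinite completion of $F^\times/U^r$, and the image of $G_F^x$ with $U^x/U^r$ for $0<x\le r$. Inclusions of open subgroups correspond to norms, and transfers to inclusions of fields. We also have $N_{L|F}(U_L^{x_L})\subset U^x$.

Let $\theta:F^\times/U^r\to F'^\times/U'^r$ be an isomorphism preserving the valuation and the filtration by the $U^x$. We write $\theta(x)$ for any representative of the image of $x$. For $0<s\le\lceil r\rceil$, it induces a multiplicative bijection $\mathfrak o/\mathfrak p^s\to\mathfrak o'/\mathfrak p'^s$ sending $0$ to $0$.

**Definition 1.** — *We say that $\theta$ is additive at level $s$ if this bijection is an isomorphism of rings. An $s$-isomorphism $F\to F'$ is an isomorphism $F^\times/U^s\to F'^\times/U'^s$ which preserves the valuation and the filtration and is additive at level $s$.*

Fix a uniformiser $\pi$ of $F$. An $s$-isomorphism amounts to a ring isomorphism $\rho:\mathfrak o/\mathfrak p^s\to\mathfrak o'/\mathfrak p'^s$ together with the class modulo $U'^s$ of a uniformiser $\pi'$ lifting $\rho(\pi)$; the formula is $\theta(u\pi^i)=\rho(u)\pi'^i$. It is thus the same as an isomorphism of Deligne's triples at level $\lceil s\rceil$. A ring isomorphism respects multiplicative representatives, so *two $s$-isomorphisms which agree on the residue field and on one uniformiser are equal*.

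**Theorem 2** (Deligne). — *Let $n\ge1$ be an integer. An $n$-isomorphism $\theta:F\to F'$ determines an isomorphism $\mathrm{Del}(\theta):\Pi_n(F)\to\Pi_n(F')$, up to inner automorphisms, which induces $\theta$ under reciprocity. The construction is compatible with composition, and gives the obvious isomorphism when $\theta$ comes from an isomorphism of fields.*

See [5, 2.8, 3.5, 3.6.1], or the summary in [8, §2.1].

**Theorem 3** (Abrashkin). — *Every automorphism of the profinite group $G_{k((t))}$ which preserves the ramification filtration is induced by an automorphism of the separable closure restricting to a continuous automorphism of $k((t))$.*

See [2], Theorem A and the paragraph following it. There is no restriction on $p$.

**Lemma 4** (cf. [16, §2.2]). — *Let $L|F$ be ramified and cyclic of degree $p$, with break $c$, and put $s=(1-1/p)c$. The norm induces a ring isomorphism $\mathfrak o_L/\mathfrak p_L^s\to\mathfrak o/\mathfrak p^s$.*

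For $x,y\in\mathfrak o_L$, expanding the product shows that $N(x+y)-N(x)-N(y)$ is the trace of an element of $\mathfrak o_L$. By (3), it lies in $\mathfrak p^s$. The ring homomorphism $\mathfrak o_L\to\mathfrak o/\mathfrak p^s$ so obtained has kernel $\mathfrak p_L^s$, and is surjective by counting. ∎

**Lemma 5.** — *If $L\subset F^{<r}$ is finite and galoisian over $F$, then $\mathrm{Gal}(L|F)$ acts faithfully on $L^\times/U_L^{r_L}$. The group $\Pi_r(F)$ has trivial centre, and has only finitely many open subgroups of each index.*

An element $\sigma$ acting trivially fixes the residue field and satisfies $i(\sigma)\ge r_L$, so $\sigma=1$. A central element of $\Pi_r(F)$ acts trivially on every $\Pi_{r_L}(L)^{\rm ab}$, hence on every such $L$.

The abelianisation of an open subgroup is topologically finitely generated, so an open subgroup has only finitely many open normal subgroups of a given prime index. As the finite quotients of $\Pi_r(F)$ are solvable, it has only finitely many open normal subgroups of each index. The last assertion follows. ∎

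## 4. Recovering the filtration

Let $\alpha:\Pi_r(F)\to\Pi_{r'}(F')$ be an isomorphism of profinite groups. For a finite extension $L$ of $F$ in $F^{<r}$, let $L'$ be the extension of $F'$ corresponding to it under $\alpha$.

**Proposition 6.** — *The fields $F$ and $F'$ have isomorphic residue fields, $r=r'$, and $\alpha$ preserves the ramification filtration.*

The torsion subgroup of $\Pi_{r_L}(L)^{\rm ab}$ is $\mathfrak o_L^\times/U_L^{r_L}$, of order
$$(q_L-1)\,q_L^{\lceil r_L\rceil-1}.$$
Its prime-to-$p$ part is cyclic. Its $p$-part is not cyclic if $r_L>1$ and $q_L>p$, as happens for suitable tame $L$. Hence $p=p'$. Comparing orders, we get $q_L=q_{L'}$ and $\lceil r_L\rceil=\lceil r'_{L'}\rceil$ for every $L$. In particular, $\alpha$ preserves residual degrees, ramification indices and the inertia subgroup.

Apply this to a totally ramified extension of $L$ of degree $d$ prime to $p$. We get $\lceil dr_L\rceil=\lceil dr'_{L'}\rceil$. Letting $d$ grow gives $r_L=r'_{L'}$, and in particular $r=r'$.

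Now let $L|F$ be galoisian, let $C$ be a cyclic subgroup of its inertia group, and put $M=L^C$. Formula (2) for $L|M$ gives
$$\sum_{\sigma\in C,\ \sigma\neq1}i(\sigma)=|C|\,r_M-r_L,$$
so this sum is preserved by $\alpha$. All generators of $C$ have the same $i(\sigma)$. By induction on $|C|$, we get $i(\alpha\sigma)=i(\sigma)$. Thus $\alpha$ preserves the lower numbering on every finite quotient, and therefore the upper numbering. ∎

**Corollary 7.** — *For every finite $L\subset F^{<r}$, the map $\alpha$ induces an isomorphism*
$$\theta_L:L^\times/U_L^{r_L}\to L'^\times/U_{L'}^{r_L}$$
*preserving the valuation and the filtration. These maps commute with norms and inclusions. If $L|F$ is galoisian, then $\theta_L\circ\sigma=\alpha(\sigma)\circ\theta_L$ for $\sigma\in\mathrm{Gal}(L|F)$.*

The unramified quotient of $\Pi_{r_L}(L)$ acts faithfully on the tame inertia group, and Frobenius is the element which acts by $x\mapsto x^{q_L}$. So $\alpha$ preserves Frobenius. It therefore preserves the subgroup of the abelianisation lying over the integral powers of Frobenius, which is $L^\times/U_L^{r_L}$, together with its valuation. The rest follows from prop. 6 and the functoriality of the reciprocity map. ∎

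*Remark 8.* — Let $T|F$ be tame, of ramification index $d$. Then $T\subset F^{<r}$, and passing to $T$ multiplies $r$, $e$, $e'$ and $\lambda(F,r)$ by $d$. If $\theta_T$ is additive at level $ds$, then $\theta_F$ is additive at level $s$, by compatibility with inclusions. We may therefore make tame extensions freely.

**Lemma 9.** — *Either $e=e'$, or $r\le\min(pe_1,pe'_1)$. In both cases, $\lambda(F,r)=\lambda(F',r)$.*

By symmetry, it is enough to exclude the case $e<e'$, $r>pe_1=e_1+e$. After a tame extension, there is an integer $i$ with $e_1<i<r-e$. If $u$ has level $i$, then $u^p$ has level $i+e<r$. But $\theta_F(u)^p$ has level at least $\min(pi,i+e')>i+e$, a contradiction. ∎

## 5. Recovering the addition below the level $pe_1$

We begin with a statement which gives no estimate at all.

**Lemma 10.** — *Given a finite field $k$ and an integer $N\ge1$, there is an integer $R\ge N$ with the following property. If $F$ and $F'$ have residue field $k$ and $r,e,e'\ge R$, then, for every isomorphism $\alpha:\Pi_r(F)\to\Pi_r(F')$, the map $\theta_F$ is additive at level $N$.*

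By prop. 6, $\alpha$ induces an isomorphism $\Pi_R(F)\to\Pi_R(F')$. As $e,e'\ge R$, both fields are $R$-isomorphic to $k((t))$. By th. 2, it is enough to treat automorphisms of $\Pi_R(k((t)))$.

Let $A_R$ be the group of these automorphisms. It is profinite, because $\Pi_R(k((t)))$ has finitely many open subgroups of each index. Prop. 6 gives continuous maps $A_{R+1}\to A_R$. For $R\ge N$, let $B_R\subset A_R$ consist of the automorphisms whose $\theta$ is not additive at level $N$. This condition depends only on the action on a finite quotient of the abelianisation, so $B_R$ is closed. Moreover $B_{R+1}$ maps into $B_R$.

If no $B_R$ were empty, their inverse limit would be nonempty. An element of it would be an automorphism of $G_{k((t))}=\varprojlim\Pi_R(k((t)))$ which preserves the filtration and is not additive at level $N$. But by th. 3 it acts on $k((t))^\times$ through an automorphism of the field. So some $B_R$ is empty. ∎

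We return to the isomorphism $\alpha$ of §4.

**Proposition 11.** — *If $r\le pe_1$, then $\theta_F$ is additive at level $(1-1/p)r$.*

Choose positive integers $c,d$ prime to $p$ such that $c/d<r$, with $c/d$ so close to $r$ that
$$\lceil(1-1/p)c/d\rceil=\lceil(1-1/p)r\rceil.$$
Let $L_0|F$ be totally ramified of degree $d$. Since $c<dr\le pe_1(L_0)$, we can build a tower $L_0\subset L_1\subset\cdots$ in which each step is ramified and cyclic of degree $p$, with break $c$. By induction, $L_j\subset F^{<r}$ and
$$r_{L_j}=c+p^j(dr-c).$$

The residue field stays the same along the tower, whereas $r_{L_j}$, $e_{L_j}$ and $e_{L'_j}$ tend to infinity or are infinite. By lemma 10, $\theta_{L_j}$ is additive at level $s=(1-1/p)c$ for large $j$.

The steps of the tower $L'_0\subset L'_1\subset\cdots$ also have break $c$ (prop. 6). By lemma 4, the norms induce ring isomorphisms
$$\mathfrak o_{L_j}/\mathfrak p_{L_j}^s\to\mathfrak o_{L_0}/\mathfrak p_{L_0}^s,\qquad
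\mathfrak o_{L'_j}/\mathfrak p_{L'_j}^s\to\mathfrak o_{L'_0}/\mathfrak p_{L'_0}^s.$$
As $\theta_{L_0}\circ N=N\circ\theta_{L_j}$, the map $\theta_{L_0}$ is additive at level $s$. By Remark 8, $\theta_F$ is additive at level $s/d$, which is what we want. ∎

## 6. Recovering the addition in general

Above the level $pe_1$, the ring to be recovered is no longer killed by $p$. We shall find its defining Eisenstein equation with the help of a $p$-th root of $1$.

**Proposition 12.** — *For every isomorphism $\alpha:\Pi_r(F)\to\Pi_r(F')$, the map $\theta_F$ is additive at level $\lambda=\lambda(F,r)$.*

By prop. 11 and lemma 9, we may suppose that $r>pe_1$ and $e=e'<+\infty$, so that $\lambda=r-e_1$. We use induction on $\lceil r/e\rceil$, which is unchanged by tame extensions. Replacing $F$ and $F'$ by their maximal abelian extensions of exponent dividing $p-1$, which correspond under $\alpha$, we may suppose that both contain the $p$-th roots of $1$.

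Let $\zeta\in F$ be a primitive $p$-th root of $1$, let $\pi$ be a uniformiser of $F$, and let $K|F$ be unramified of degree $p$. Put $L=K(y)$, where $y^p=\pi$. Every $x\in F^\times$ is a norm from $L$ to $K$, because $N_{K|F}(x)=x^p$ is a norm from $F(y)$ to $F$. Throughout, $v$ is normalised on $F$ or $F'$, and $N$ and $\mathrm{Tr}$ refer to $L|K$ or $L'|K'$.

The break of $L|K$ is $pe_1<r$, so $L\subset F^{<r}$, and $L'|K'$ is cyclic with the same break. We have $r_L=p(r-e)$ and $r_L/e_L=r/e-1$. By induction, $\theta_L$ is additive at level
$$\lambda(L,r_L)=\max\big((p-1)(r-e),\ p(\lambda-e)\big).$$
Now $(p-1)(r-e)-\lambda=(p-2)(r-pe_1)\ge0$. Hence $\theta_L$ is additive at level
$$\lambda_L=\max\big(\lambda,\ p(\lambda-e)\big).$$
In particular it identifies the residue fields of $L$ and $L'$. Let $W$ be their common ring of Witt vectors, so that $\mathfrak o_K=W[\pi]$ and $\mathfrak o_L=W[y]$. The ring isomorphism induced by $\theta_L$ at level $\lambda_L$ is $W$-linear.

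*The image of $\zeta$.* Put $z=\theta_K(\zeta)\in K'$. Then $v(z-1)=e_1$ and $v(z^p-1)\ge r$, so
$$v(\Phi_p(z))\ge\lambda.\tag{4}$$
The difference of two distinct $p$-th roots of $1$ has valuation $e_1$, so at most one of them satisfies $v(z-\xi)>e_1$. Factoring $z^p-1$, we find one, say $\zeta'$, such that $v(z-\zeta')\ge r-e>e_1$. As $v(z-1)=e_1$, we have $\zeta'\ne1$.

*The image of $y$.* Put $y'=\theta_L(y)$, a uniformiser of $L'$. Define $\sigma\in\mathrm{Gal}(L|K)$ by $\sigma y=\zeta y$, and put $\sigma'=\alpha(\sigma)$. By cor. 7, for $0<j<p$,
$$\sigma'(y'^j)=\zeta'^jy'^j(1+\varepsilon_j),\qquad v(\varepsilon_j)\ge r-e.$$
Taking traces gives
$$(1-\zeta'^j)\,\mathrm{Tr}(y'^j)=\zeta'^j\,\mathrm{Tr}(y'^j\varepsilon_j).$$
By (3), the trace raises valuations by at least $e$. Therefore $v(\mathrm{Tr}(y'^j))\ge r-e_1=\lambda$. By Newton's identities, the minimal polynomial of $y'$ over $K'$ is congruent to
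$$Y^p-\pi'\pmod{\mathfrak p_{K'}^\lambda},\tag{5}$$
where $\pi'=(-1)^{p-1}N(y')$ is a uniformiser of $K'$.

*The image of an arbitrary element.* Let $x\in\mathfrak o$ be nonzero. Write $x=N(h(y))$, where $h=Y^ih_0\in W[Y]$ and $h_0(y)$ is a unit. Additivity gives $\theta_L(h(y))\equiv h(y')$ modulo $U_{L'}^{\lambda_L}$. Taking norms, we get $\theta_K(x)\equiv N(h(y'))$ modulo $U_{K'}^\lambda$.

Let $g\in W[X]$ be the determinant of multiplication by $h$ on the free $W[X]$-module $W[X][Y]/(Y^p-X)$. Determinants commute with base change, so (5) gives
$$x=g(\pi),\qquad\theta_K(x)\equiv g(\pi')\pmod{\mathfrak p_{K'}^\lambda},\qquad g(0)=h(0)^p.\tag{6}$$

*The Eisenstein equation.* Let $P\in W[X]$ be the minimal polynomial of $\pi$. Apply (6) to $x=\zeta$. An element of norm $\zeta$ is a principal unit, so we can choose $h$ with $h(0)=1$, and then $g(0)=1$. Since $\Phi_p(g(\pi))=0$, we have
$$\Phi_p(g(X))=P(X)\,a(X)$$
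for some $a\in W[X]$. At $X=0$ this reads $p=P(0)a(0)$. As $P$ is an Eisenstein polynomial, $a(0)$ is a unit, and so is $a(\pi')$. But $g(\pi')\equiv z$ modulo $\mathfrak p_{K'}^\lambda$, so (4) yields $v(P(\pi'))\ge\lambda$.

There is therefore a homomorphism of $W$-algebras $\mathfrak o_K\to\mathfrak o_{K'}/\mathfrak p_{K'}^\lambda$ sending $\pi$ to $\pi'$. By (6), it sends every nonzero $x\in\mathfrak o$ to the class of $\theta_K(x)$, which is that of $\theta_F(x)$. So $\theta_F$ is additive at level $\lambda$. ∎

## 7. Beyond Deligne's bound

We now go from rings to groups. We say that an isomorphism $\alpha:\Pi_r(F)\to\Pi_r(F')$ *induces* an $n$-isomorphism $\theta$ if $\theta_F$ reduces to $\theta$ modulo $U^n$.

**Proposition 13.** — *Suppose that $r\le\min(pe_1,pe_1')$, and put $n=\lceil(1-1/p)r\rceil$. Every $n$-isomorphism $F\to F'$ is induced by an isomorphism $\Pi_r(F)\to\Pi_r(F')$.*

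In characteristic $0$, put $L=F(\sqrt[p]\pi)$. After adjoining the $p$-th roots of $1$, a tame extension of ramification index $d$ say, $L|F$ becomes cyclic with break $dpe_1$. It follows that $r_L=r$, and that $G_F^r$ permutes the $p$-th roots of $\pi$ transitively. By (1), the inclusion $G_L\subset G_F$ induces an isomorphism $\Pi_r(L)\to\Pi_r(F)$.

On multiplicative groups, this isomorphism is the norm. Now $N\big(\sum a_i\pi^{i/p}\big)\equiv\sum a_i^p\pi^i\pmod p$ for $a_i\in\mathfrak o$. As $n\le e$, the norm gives an $n$-isomorphism $L\to F$.

In characteristic $p$, put $L=F$. Define $L'$ from $F'$ in the same way. We are reduced to $L$ and $L'$, for which $e_L,e_{L'}\ge\lceil r\rceil$. Both are then $\lceil r\rceil$-isomorphic to $k((t))$. Every $n$-automorphism of $k((t))$ comes from an automorphism of that field. So every $n$-isomorphism $L\to L'$ lifts to an $\lceil r\rceil$-isomorphism. Apply th. 2, and pass to the quotients $\Pi_r$ by prop. 6. ∎

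**Proposition 14.** — *Let $n>e$ be an integer and put $r=n+e_1$. Every $n$-isomorphism $\theta:F\to F'$ is induced by an isomorphism $\Pi_r(F)\to\Pi_r(F')$.*

Here $e'=e$, because the valuation of $p$ can be read in $\mathfrak o/\mathfrak p^n$. Let $\theta$ be given by $\rho$ and $\pi\mapsto\pi'$. Put $d=p(p-1)$, let $T|F$ be unramified of degree $p-1$, and put
$$L=T(y),\qquad y^d=\pi,\qquad K=T(y^p).$$
Then $K$ is the maximal abelian extension of $F$ of exponent dividing $p-1$. It contains a primitive $p$-th root $\zeta$ of $1$, so $L|F$ is galoisian. The break $pe$ of $L|K$ is smaller than $r_K=(p-1)n+e$. Hence $L\subset F^{<r}$, and
$$s=r_L=d(r-e)$$
is an integer, at most $dn$. Define $T',y',K',L'$ from $F'$ and $\pi'$ in the same way.

The isomorphism $\rho$ extends to $\mathfrak o_T/\pi^n\to\mathfrak o_{T'}/\pi'^n$. Since $\mathfrak o_L=\mathfrak o_T[Y]/(Y^d-\pi)$, it extends further to $\rho_L:\mathfrak o_L/\pi^n\to\mathfrak o_{L'}/\pi'^n$, with $y\mapsto y'$. By reduction we obtain an $s$-isomorphism $\eta:L\to L'$ such that $\eta(y)=y'$.

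Let us show that $\eta$ is equivariant. A lift $z$ of $\rho_L(\zeta)$ satisfies $v(\Phi_p(z))\ge n$. At most one of the $p-1$ linear factors of $\Phi_p(z)$ has valuation $>e_1$. So there is a primitive $p$-th root $\zeta'$ of $1$ with
$$v(z-\zeta')\ge n-(p-2)e_1=r-e=s/d.$$
Thus $\eta(\zeta)=\zeta'$. Since $s/d>e_1$, the group $\mu_d$ of $d$-th roots of $1$ injects into the multiplicative group modulo $U^s$ on both sides, and $\eta$ carries $\mu_d(L)$ onto $\mu_d(L')$.

An element $\sigma$ of $H=\mathrm{Gal}(L|F)$ is given by a power of Frobenius on $T$ and by $\xi=\sigma y/y\in\mu_d$, and all such pairs occur. Define $\sigma'\in H'=\mathrm{Gal}(L'|F')$ by the same power of Frobenius and by $\eta(\xi)$. The $s$-isomorphisms $\eta\sigma$ and $\sigma'\eta$ agree on the residue field and on $y$, so they are equal. By lemma 5, $\sigma\mapsto\sigma'$ is an isomorphism $H\to H'$.

By th. 2, $\mathrm{Del}(\eta):\Pi_s(L)\to\Pi_s(L')$ is compatible with the outer actions of $H$ and $H'$. As $\Pi_s(L)$ has trivial centre, the extension
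$$1\to\Pi_s(L)\to\Pi_r(F)\to H\to1$$
is determined by its outer action. Indeed, conjugation gives
$$\Pi_r(F)\simeq\mathrm{Aut}\,\Pi_s(L)\times_{\mathrm{Out}\,\Pi_s(L)}H.$$
The same holds for $F'$. So $\mathrm{Del}(\eta)$ extends to an isomorphism $\alpha:\Pi_r(F)\to\Pi_r(F')$ lifting $\sigma\mapsto\sigma'$. It is continuous because $\Pi_s(L)$ is open.

It remains to see that $\alpha$ induces $\theta$. By prop. 12, it induces some $n$-isomorphism. As $\theta_L=\eta$, the map $\theta_F$ agrees with $\theta$ on the residue field. Put $\epsilon=(-1)^{p-1}$. Taking the norm of $y$ to $K$ gives $\theta_K(\epsilon y^p)=\epsilon y'^p$. Raising to the power $p-1$ gives $\theta_F(\epsilon\pi)=\epsilon\pi'$, since $K|F$ is tame. The two $n$-isomorphisms thus agree on a uniformiser as well, and are equal. ∎

## 8. The classification

We first determine how much of $\alpha$ is seen by the $\lambda$-isomorphism it induces.

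**Proposition 15.** — *Put $\lambda=\lambda(F,r)$. If an automorphism $\alpha$ of $\Pi_r(F)$ induces the identity of $F^\times/U^\lambda$, then it induces an inner automorphism of $\Pi_\lambda(F)$.*

For finite $L\subset F^{<\lambda}$, we have $\lambda_L\le\lambda(L,r_L)$. If $\lambda=(1-1/p)r$, this follows from the convexity of $\psi_{L|F}$. If $\lambda=r-e_1$, it holds because $\lambda_L=r_L-e(L|F)e_1$. By prop. 12, $\theta_L$ therefore reduces to a $\lambda_L$-isomorphism $\bar\theta_L$.

Consider first the fields $T=T_0(\varpi)$, where $\varpi^d=\pi$, the integer $d$ is prime to $p$, and $T_0|F$ is finite, unramified and contains $\mu_d$. They are galoisian over $F$ and exhaust its maximal tame extension. The field $T'$ contains $T_0$, and $\theta_T(\varpi)^d\equiv\pi$ modulo $U_{T'}^{\lambda_T}$. So $\bar\theta_T(\varpi)$ is represented by a $d$-th root of $\pi$. Hence $T'=T$, and $\bar\theta_T$ is given by a unique element of $\mathrm{Gal}(T|F)$. These elements are compatible. Modifying $\alpha$ by an inner automorphism, we may suppose that $\bar\theta_T$ is the identity for every such $T$.

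Now let $L\subset F^{<\lambda}$ be finite and galoisian over $F$. Enlarging it, suppose that its maximal tame subextension is one of these fields $T$. Put $m=[L:T]$, let $y$ be a uniformiser of $L$, and put $y'=\theta_L(y)$. Let $f$ and $g$ be the minimal polynomials of $y$ and $y'$ over $T$. Extend $v$ to the separable closure.

Let $a$ lie in a larger tame field $T_1$ of the same kind, with $v(a)>v(y)$. By additivity, $\bar\theta_{LT_1}(a-y)=a-y'$. Taking norms to $T_1$, we get
$$v\big(f(a)-g(a)\big)\ge\lambda+v(f(a))=\lambda+m\,v(y).$$
Write $f-g=\sum b_iX^i$. The maximal tame extension has an infinite residue field and a dense value group. So we can choose $a$ with $v(a)$ arbitrarily close to $v(y)$ and with $v(\sum b_ia^i)=\min v(b_ia^i)$. It follows that $v(b_i)+i\,v(y)\ge\lambda+m\,v(y)$ for every $i$. Since $g(y')=0$, we get
$$v(f(y'))\ge\lambda+m\,v(y).$$

Choose $\sigma\in\mathrm{Gal}(L|T)$ for which $x=v_L(y'/\sigma y-1)$ is maximal. The last inequality reads
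$$\sum_{\tau\in\mathrm{Gal}(L|T)}\min(i(\tau),x)\ge e(L|F)\,\lambda.$$
The other elements of the inertia group have $i(\tau)=0$, so (2) gives $x\ge\lambda_L$. This exceeds $i(\tau)$ for every $\tau\neq1$, and Krasner's lemma gives $L'=L$. Moreover $\bar\theta_L=\sigma$, since they agree on $y$ and on the residue field. By cor. 7 and lemma 5, $\alpha$ acts on $\mathrm{Gal}(L|F)$ as conjugation by $\sigma$. By compactness, it is inner on $\Pi_\lambda(F)$. ∎

We can now put everything together.

**Theorem 16.** — *Let $F,F'$ be local fields with finite residue fields, of any characteristics, and let $r,r'>0$ be real numbers. The profinite groups $G_F/G_F^r$ and $G_{F'}/G_{F'}^{r'}$ are isomorphic if and only if $r=r'$ and the rings $\mathfrak o/\mathfrak p^{\lambda(F,r)}$ and $\mathfrak o'/\mathfrak p'^{\lambda(F',r)}$ are isomorphic.*

**Theorem 17.** — *Suppose that these conditions hold. Then $\lambda(F,r)=\lambda(F',r)$; call this number $\lambda$. Every isomorphism $\Pi_r(F)\to\Pi_r(F')$ preserves the ramification filtration and induces a $\lambda$-isomorphism $F\to F'$, and every $\lambda$-isomorphism arises in this way. Two isomorphisms induce the same $\lambda$-isomorphism if and only if the isomorphisms $\Pi_\lambda(F)\to\Pi_\lambda(F')$ they induce differ by an inner automorphism.*

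An isomorphism of groups gives $r=r'$ and preserves the filtration (prop. 6). It gives the equality of the two levels (lemma 9) and a $\lambda$-isomorphism (prop. 12).

Conversely, suppose that $r=r'$ and that the two rings are isomorphic, of length $n$. Then $n$-isomorphisms $F\to F'$ exist; let $\theta$ be any one of them. Notice that $p$ vanishes in $\mathfrak o/\mathfrak p^{\lambda(F,r)}$ exactly when $r\le pe_1$. If it vanishes in both rings, prop. 13 applies. Otherwise $n>e$ and $r\le n+e_1$. Prop. 14 then gives an isomorphism of the groups $\Pi_{n+e_1}$ inducing $\theta$, and it passes to the quotients $\Pi_r$ by prop. 6.

The last assertion follows from prop. 15 in one direction, and by abelianising in the other. ∎

*Examples 18.* — We have $\Pi_r(\mathbf Q_p)\simeq\Pi_r(\mathbf F_p((t)))$ exactly when $r\le p/(p-1)$.

For $\mathbf Q_2(\sqrt{-1})$ and $\mathbf Q_2(\sqrt2)$, the rings $\mathfrak o/\mathfrak p^3$ are both $\mathbf Z[X]/(X^2-2,2X)$. The rings $\mathfrak o/\mathfrak p^4$ differ, for $-1$ is a square in only one of them. So the groups $\Pi_r$ of these two fields are isomorphic exactly when $r\le5$, whereas th. 2 reaches only $r=3$.

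*Remark 19.* — The level $\lambda$ in th. 17 cannot be raised in characteristic $p$ either. Let $F$ have characteristic $p$, and let $L|F$ be cyclic of degree $p$ with break $c>p$. Then $\Pi_c(L)\to\Pi_c(F)$ is an isomorphism inducing the norm. Let $b_1,\dots,b_{p-1}$ be the first $p-1$ elementary symmetric functions of the conjugates of a uniformiser $y$ of $L$. Computing the different shows that $\min v(b_i)=n$, where $n=\lceil(1-1/p)c\rceil$. So $N(1+ay)-1-N(ay)=\sum a^ib_i$ has valuation $n$ for some $a\in k$, and the norm is not additive at level $n+1$.

**Corollary 20.** — *Let $F$ have characteristic $0$, and let $r>v(e)+(p+1)e_1$. Let $F'$ be a local field over which the same finite groups occur as over $F$, as Galois groups of extensions with all upper breaks $<r$. Then $F'\simeq F$.*

A profinite group with finitely many open subgroups of each index is determined by its finite quotients [7, §16.10]. So $\Pi_r(F)\simeq\Pi_r(F')$, and th. 16 gives $\mathfrak o/\mathfrak p^n\simeq\mathfrak o'/\mathfrak p'^n$ with $n>v(e)+e+e_1$.

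The rest is a standard argument in the manner of Krasner. We have $e'=e$, and we may identify the residue fields. The Eisenstein polynomial $P=\sum a_iX^i\in W(k)[X]$ of $\pi$ satisfies $v(P(\pi'))\ge n$ for some uniformiser $\pi'$ of $F'$. Write
$$p^{-1}P(\pi'(1+X))=\sum_jc_jX^j,\qquad c_j=p^{-1}\sum_i\binom ij a_i\pi'^i.$$
For $j\ge1$, the nonzero terms of $c_j$ have distinct valuations modulo $e$. Hence $v(c_1)\le v(e)$. As $v\binom ij\ge v(i)-v(j)$, we also get $v(c_j)\ge v(c_1)-(j-1)e_1$. But $v(c_0)\ge n-e>v(c_1)+e_1$. Either $c_0=0$, or the Newton polygon has a first side of length $1$. In both cases $P$ has a root in $F'$. So $F$ embeds in $F'$, and the two fields have the same degree over $\mathbf Q_p$. ∎

*Remark 21.* — Suppose that an isomorphism $G_F\to G_{F'}$ carries $G_F^r$ onto $G_{F'}^r$ for an unbounded set of $r$. By prop. 12, the induced map $F^\times\to F'^\times$ is additive at every level, so it extends to an isomorphism of fields. By prop. 15 and compactness, the given isomorphism comes from this one up to an inner automorphism. We thus recover Mochizuki's theorem, under a weaker hypothesis.

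## 9. Refined mass formulae determine the field

For an integer $n\ge1$ and a finite group $\Gamma$, put
$$m_F(n,\Gamma)=\sum_Eq^{-c(E)}.$$
Here $E$ runs through the totally ramified separable extensions of $F$ of degree $n$, in a fixed separable closure, whose galoisian closure has group isomorphic to $\Gamma$. Serre's formula is $\sum_\Gamma m_F(n,\Gamma)=n$. For $n=p$, these are the contributions considered in [4, §9], which involve only $q$, $e$ and the mod-$p$ cyclotomic character. We need two more lemmas.

**Lemma 22.** — *Let $0<s<r$ and $\varepsilon>0$. Then $s_L\le\varepsilon r_L$ for all sufficiently large finite extensions $L$ of $F$ in $F^{<r}$.*

By convexity, $s_L/r_L$ does not increase when $L$ grows. So it suffices to find one such $L$, and we may first enlarge $F$ inside $F^{<r}$.

In characteristic $0$, adjoin the $p$-th roots of $1$. As long as $r>pe_1$, adjoining a $p$-th root of a uniformiser keeps us in $F^{<r}$ and lowers $r/e$ by $1$. We may therefore suppose that $r\le pe_1$. After a tame extension, there is an integer $c$ prime to $p$ with $s<c<r$. In a tower of cyclic extensions of degree $p$ with break $c$, as in prop. 11, we have $s_{L_j}=s$, while $r_{L_j}$ tends to infinity. ∎

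**Lemma 23.** — *The group $\Pi_r(F)$ has no element of order $p$.*

Suppose that $\gamma$ has order $p$. There is an $s\in\,]0,r[$ such that $\gamma|_L\notin\mathrm{Gal}(L|F)^s$ for all large finite galoisian $L\subset F^{<r}$. Choose $\varepsilon>0$ with $p\varepsilon\le\min(1/p,\,e_1/r)$, and choose such an $L$ with $s_L\le\varepsilon r_L$.

Let $M$ be the fixed field of $\gamma$ in $L$. Then $s_M\le s_L$, $r_L\le pr_M$ and $r_M\le e(M|F)r$. Hence
$$s_M\le\min\big(r_M/p,\ e_1(M)\big).$$
The image of $\gamma$ in $\Pi_{r_M}(M)^{\rm ab}$ is the class of a principal unit $u$ with $u^p\in U_M^{r_M}$. By (1) and the choice of $s$, the level $i$ of $u$ is $<s_M$. As $i<e_1(M)$, the level of $u^p$ is exactly $pi$. This is $<r_M$, a contradiction. ∎

**Theorem 24.** — *Let $F$ and $F'$ be local fields with finite residue fields. If $m_F(n,\Gamma)=m_{F'}(n,\Gamma)$ for all $n$ and $\Gamma$, then $F\simeq F'$.*

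For totally ramified $E|F$ of degree $n$, the number $c(E)$ is the Swan conductor of the permutation representation on the $n$ embeddings of $E$. The orbits of the normal subgroup $G_F^u$ on these embeddings have a common size $o_E(u)$, which is nonincreasing in $u$, and
$$c(E)=n\int_0^{+\infty}\Big(1-\frac1{o_E(u)}\Big)\,du.\tag{7}$$

*A sequence of extensions.* Fix an irrational $r>0$. Write $\Pi_r(F)=I\rtimes Z$, where $I$ is the inertia subgroup and $Z\simeq\hat{\mathbf Z}$ is generated by a lift of Frobenius. Choose open subgroups $J_1\supset J_2\supset\cdots$ of $I$, normal in $\Pi_r(F)$, with trivial intersection. The fixed field $E_j$ of $J_jZ$ is totally ramified, and its degree $n_j=(I:J_j)$ tends to infinity.

The group $\Gamma_j$ of the galoisian closure of $E_j$ is the semidirect product of $I/J_j$ by the image of $Z$ in $\mathrm{Aut}(I/J_j)$. As $Z$ acts faithfully on the tame quotient of $I$, we have
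$$\Pi_r(F)=\varprojlim\Gamma_j.$$
A group of order $n$ is generated by at most $\log_2n$ elements, so $|\Gamma_j|\le n_j^{1+\log_2n_j}$. By (7), $c(E_j)\le rn_j$. Hence
$$m_{F'}(n_j,\Gamma_j)=m_F(n_j,\Gamma_j)\ge q^{-rn_j}.\tag{8}$$

*Reduction to characteristic $0$.* By (8), every $\Gamma_j$ is a quotient of $G_{F'}$. Letting $r$ vary and using symmetry, we see that $G_F$ and $G_{F'}$ have the same finite quotients. By class field theory, $p$ is the only prime $\ell$ such that $(\mathbf Z/\ell^a)^2$ is a quotient of $G_F$ for all $a$. Next, $q-1$ is the largest $m$ prime to $p$ such that $(\mathbf Z/m)^2$ is a quotient. Finally, $F$ has characteristic $p$ if and only if $(\mathbf Z/p)^a$ is a quotient for all $a$. So $F$ and $F'$ have the same residue field and the same characteristic. In characteristic $p$, we are done.

*Masses bound ramification.* In characteristic $0$, the group $G_{F'}$ is topologically generated by a finite number $g$ of elements [12, VII, §4]. The number of terms in $m_{F'}(n_j,\Gamma_j)$ is at most the number of homomorphisms $G_{F'}\to\Gamma_j$ times the number of subgroups of $\Gamma_j$. It is therefore at most
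$$|\Gamma_j|^{\,g+\log_2|\Gamma_j|}=q^{o(n_j)}.$$
By (8), one of these terms comes from an extension $E'_j|F'$ with $c(E'_j)\le(r+o(1))n_j$. Its galoisian closure provides a surjection $\beta_j:G_{F'}\to\Gamma_j$.

There are only finitely many continuous homomorphisms from $G_{F'}$ to each $\Gamma_i$. Passing to a subsequence, we may suppose that, for every $i$, the composite of $\beta_j$ with $\Gamma_j\to\Gamma_i$ is eventually independent of $j$. In the limit we obtain a continuous surjection
$$\beta:G_{F'}\to\Pi_r(F).$$

Let $s>r$. By (7),
$$s\Big(1-\frac1{o_{E'_j}(s)}\Big)\le r+o(1).$$
So $o_{E_j'}(s)$ is bounded by an integer $B$ independent of $j$. As $\Gamma_j$ acts faithfully on the embeddings of $E'_j$, the group $\beta_j(G_{F'}^s)$ has exponent dividing $B!$. The same is then true of $\beta(G_{F'}^s)$. This is a pro-$p$ group, so it is trivial by lemma 23.

The breaks of finite extensions are rational and $r$ is not, so $G_{F'}^r$ is the closure of $\bigcup_{s>r}G_{F'}^s$. Hence $\beta$ induces a surjection $\Pi_r(F')\to\Pi_r(F)$. By symmetry, there is one in the other direction. A surjective endomorphism of a finitely generated profinite group is bijective [7, §16.10], so $\Pi_r(F)\simeq\Pi_r(F')$.

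This holds for every irrational $r>0$, and cor. 20 gives $F\simeq F'$. ∎

## 10. Acknowledgements

The question, and the use of the maximal abelian extension of exponent dividing $p-1$, come from Dalawat's paper [4]. Recovering $p$, $q$, inertia and Frobenius from abelianisations is a standard anabelian device, used for instance in [10]. Reading a ramification filtration off the differents of subextensions follows Tamagawa's treatment of curves [15]. Lemma 4 is the basic congruence of the theory of fields of norms of Fontaine and Wintenberger [16], a theory which Abrashkin also uses to pass from characteristic $p$ to characteristic $0$. The map $h\mapsto g$ in §6 is a kummerian analogue of Coleman's norm operator [3].
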